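\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand\C{{\mathbb C}}
\newcommand\F{{\mathbb F}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\T{{\mathbb T}}
\newcommand\GG{{\mathbb G}}
\newcommand\cA{{\mathcal A}}
\newcommand\cC{{\mathcal C}}
\newcommand\cE{{\mathcal E}}
\newcommand\cN{{\mathcal N}}
\newcommand\Lie{\operatorname{Lie}}
\newcommand\ns{\mathrm{ns}}
\newcommand\h{\mathrm{h}}
\newcommand\hh{\hat{\mathrm{h}}}
\newcommand\hF{\mathrm{h}_{\mathrm{Fal}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Bounding the $j$-invariant of rational points on $X_{\ns}^{+}(p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G18, 11J86; Secondary 11G10, 11G50}
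\keywords{Modular curves, non-split Cartan, $j$-invariant, Baker's method, Heegner points}

\begin{abstract}
Let $p\ge 11$ be a prime and $P$ any rational point on $X_{\ns}^{+}(p)$, and let $\delta$ be the denominator of $j(P)$. We prove that $\log|j(P)|\le p^{C}\log(2+\log\delta)$ with an effective absolute constant $C$. We also bound the height of $j(P)$ polynomially in $p$ and the largest prime factor of $\delta$. The proofs apply Baker's method to Hecke multiples of a Heegner point.
\end{abstract}

\maketitle

\section{Introduction}

Let $p\ge 11$ be a prime, and let $X_{\ns}^{+}(p)$ be the modular curve over $\Q$ attached to the normalizer of a non-split Cartan subgroup of $\mathrm{GL}_2(\F_p)$. Its $(p-1)/2$ cusps form a single Galois orbit, so $j(P)\in\Q$ for every rational point $P$. We write $\delta(P)$ for the denominator of $j(P)$. The point is \emph{integral} if $\delta(P)=1$.

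With only one orbit of cusps, Runge's method \cite{BP} is not available. Bajolet and Sha \cite{BS} applied Baker's method to modular units and proved that integral points satisfy
\begin{equation}\label{old}
\log|j(P)|<41993\cdot 13^{p}\,p^{2p+7.5}(\log p)^{2}.
\end{equation}
They obtain a smaller bound when $(p-1)/2$ has a small divisor $d\ge3$. Sha \cite{Sha} and Cai \cite{Cai} treated $S$-integral points on general modular curves, with bounds that are at least exponential both in the level and in the cardinality of $S$.

Here we apply Baker's method on the Jacobian instead. This makes the bound polynomial for every $p$, and it removes the integrality hypothesis at the cost of a double logarithm of the denominator.

\begin{theorem}\label{main1}
There is an effectively computable absolute constant $C$ such that, for every prime $p\ge11$ and every $P\in X_{\ns}^{+}(p)(\Q)$,
$$
\log|j(P)|\le p^{C}\log\bigl(2+\log\delta(P)\bigr).
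$$
\end{theorem}

Thus $\log|j(P)|$ is bounded by a fixed power of $p$ for integral points, and more generally whenever $\delta(P)\le\exp\exp p$. Our second result bounds the full logarithmic height $\h(j(P))$ in terms of the primes in the denominator.

\begin{theorem}\label{main2}
There is an effectively computable absolute constant $C$ such that, for every prime $p\ge11$ and every $P\in X_{\ns}^{+}(p)(\Q)$,
$$
\h(j(P))\le p^{C}\Bigl(1+\sum_{\ell\mid\delta(P)}\ell^{2}\Bigr),
$$
where $\ell$ runs over primes.
\end{theorem}

For a statement covering all $p\ge 11$, the dependence on $\delta(P)$ in Theorem \ref{main1} is best possible. Indeed, $X_{\ns}^{+}(11)$ is an elliptic curve of rank one whose real locus is connected and contains the cusps, see \cite{ST}. By Chebyshev's theorem on inhomogeneous approximation, the $n$-th multiple of a generator lies within $O(1/n)$ of a given cusp for infinitely many $n$. These points satisfy $|j(P)|\gg n^{11}\gg(\log\delta(P))^{11/2}$. For $p=7$ the curve is rational and Theorem \ref{main1} fails.

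The interest in these points comes from Serre's uniformity question. One expects that for $p\ge13$ all of them are CM points, so that $|j(P)|\le640320^3$. We do not prove this. Our constant $C$ is large and we have not computed it, so for integral points and small $p$ the bound \eqref{old} remains the usable one. Turcas \cite{Tu} deduces Serre's uniformity from the Bombieri--Lang conjecture. He also reports an announcement by Alp\"oge, released without proofs, which includes Vojta's conjecture and uniformity over $\Q$ for $p>2^{2^{161}}$. Our results depend neither on these statements nor on any form of the $abc$ conjecture.

The closest precedent for our approach is the work of Schoof and Tzanakis \cite{ST}, who found the integral points of $X_{\ns}^{+}(11)$ with elliptic logarithms. For general $p$ we use a factor of the Jacobian of rank one over the Hecke algebra, as Dogra and Le Fourn \cite{DLF} did for quadratic Chabauty. Our transcendence argument follows Gaudron \cite{Ga} and Bosser and Gaudron \cite{BG}. Like theirs, it uses Bost's slope method, the obstruction subgroup of Philippon and Waldschmidt \cite{PW}, Hirata-Kohno's additive factor and Chudnovsky's change of variables.

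The general estimates of \cite{Ga,BG} are more than exponential in the dimension, which here can be of order $p^2$. Two features of our proof avoid this loss. First, we extrapolate on Hecke multiples of a point, so that the rank of the set of points and the number of linear forms both grow with the dimension. Second, we bound the degree of the rank one factor by a $3$-adic argument in the spirit of Masser's estimates for small points \cite{Ma}.

\section{Notations and conventions}

Put $X=X_{\ns}^{+}(p)$. Let $J$ be its Jacobian and $g$ its genus, so that $1\le g\le p^2$. Both $X$ and $J$ have good reduction outside $p$. A non-cuspidal point of $X$ is a pair $(E,\cC)$, where $E$ is an elliptic curve and $\cC\subset\mathrm{End}(E[p])$ is a field with $p^2$ elements.

All implied constants are absolute and effective. For $y\ge0$ we write
$$
x\preceq y\quad\text{if}\quad x\le p^{O(1)}y.
$$
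A sum $\sum_v$ over the places of a number field $F$ carries the weights $[F_v:\Q_v]/[F:\Q]$. Arithmetic degrees are normalized in the same way.

Let $\cA$ be an abelian variety of dimension $n$ over $\Q$ with a symmetric ample line bundle $L$. We write $\hh$ for the N\'eron--Tate height of $L$, and $\|\cdot\|$ for the norm given by its Riemann form on $\Lie\cA(\C)$ and on the dual space. For an abelian subvariety $G$ we put $\chi(G)=\dim H^0(G,L)$, which is also the volume of $G(\C)$. On $J$ we take for $L$ the pullback of the Poincar\'e bundle, which represents twice the principal polarization. Powers and subvarieties of $J$ carry the induced bundles.

An algebraic vector in $\Lie\cA$, or an algebraic linear form on it, is \emph{integral} if it extends to the N\'eron model over a number field $F$ over which $\cA$ is semistable. Homomorphisms and Galois conjugation preserve integrality. Let $w_1,\dots,w_n$ be a $\Q$-basis of $\Lie\cA$ made of integral vectors, and let $\mathfrak n$ be the index ideal of their span in the Lie algebra of that model. The stable Faltings height satisfies
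\begin{equation}\label{falt}
\begin{gathered}
\hF(\cA)+\tfrac12\log\chi(\cA)+\frac{\log \mathrm{N}\mathfrak n}{[F:\Q]}=\log\|w_1\wedge\dots\wedge w_n\|+O(n),\\
\hF(\cA)\ge-O(n).
\end{gathered}
\end{equation}
The first formula restates the definition, and the second is Bost's lower bound; see \cite{Bo2,Ga}.

\section{Preparations}

\subsection{Hecke operators}\label{hecke}
By \cite{Ch,dSE}, $J$ is isogenous over $\Q$ to the product of the abelian varieties $A_f$, where $f$ runs over the Galois orbits of weight $2$ newforms on $\Gamma_0(p^2)$ with odd functional equation. The isogeny commutes with the Hecke operators $T_n$ for $p\nmid n$.

Let $\T\subset\mathrm{End}_\Q(J)$ be the ring that these operators generate. Then $\T_\Q$ is a product of totally real fields, has dimension $g$, and equals $\mathrm{End}_\Q(J)\otimes\Q$, see \cite{Ri}. So the abelian subvarieties of $J$ over $\Q$ correspond to the idempotents $\varepsilon$ of $\T_\Q$, and have dimension $\dim\varepsilon\T_\Q$. If $\Lambda$ is the period lattice, the $\T_\Q$-modules $\Lie J$ and $\Lambda_\Q$ are free of ranks $1$ and $2$.

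Every $\theta\in\T$ is self-adjoint for $\|\cdot\|$ and for $\hh$. Let $|\theta|$ be the largest modulus of its eigenvalues. By Sturm's bound, $\T_\Q$ has a basis $\theta_1,\dots,\theta_g$ among the $T_n$ with $n\le p^2$; thus $|\theta_i|\preceq1$. Put $\Delta=\det(\mathrm{Tr}\,\theta_i\theta_k)$. Then $\log\Delta\preceq1$, and $\Delta\varepsilon\in\T$ for every idempotent $\varepsilon$.

For a prime $\ell\ne p$, the operator $T_\ell-\ell-1$ is an isogeny. By the Eichler--Shimura relation, it sends each $\Q$-rational divisor on $X$ to a divisor that reduces to zero modulo $\ell$. Define
$$
\iota:X\to J,\qquad \iota(x)=T_3x-4x.
$$
Then $\iota$ sends rational divisors into $J_1=\ker(J(\Q)\to J(\F_3))$, which is a torsion-free group stable under $\T$.

For a cusp $c$, the point $\iota(c)\in J(\Q(\zeta_p))$ is torsion by the Manin--Drinfeld theorem. Reduction above $3$ is injective on such torsion. Hence a positive integer $m_0$ with $\log m_0\preceq1$ kills all the $\iota(c)$.

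\subsection{Cusps and periods}
Equip the Tate curve $\GG_m/t^{p\Z}$ with the basis $(\zeta_p,t)$ of its $p$-torsion. Each choice of $\cC\subset M_2(\F_p)$ then makes $t$ a local parameter at a cusp $c$. Let $\partial_c\in\Lie J\otimes\Q(\zeta_p)$ be the image of $d/dt$ under $x\mapsto x-c$. Up to $p$-th roots of unity, these vectors depend only on $c$ and are permuted transitively by the Galois group.

\begin{lemma}\label{periods}
\textup{(i)} We have $\|\partial_c\|\preceq1$. For each non-cuspidal $P\in X(\C)$ there are a cusp $c$ and a number $t$ with $0<|t|<1$ such that
$$
\log^+|j(P)|\le p\log|t|^{-1}+O(1),\qquad P-c=\exp(t\partial_c+y),\quad \|y\|\preceq|t|^2 .
$$

\textup{(ii)} Every point of $J(\C)$ has a logarithm of norm $\preceq1$, and every non-zero $\omega\in\Lambda$ has $\|\omega\|^{-1}\preceq1$. Moreover, there are $\omega_1,\omega_2\in\Lambda$ of norm $\preceq1$ that form a $\T_\Q$-basis of $\Lambda_\Q$.
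\end{lemma}

\begin{proof}
Write $t=\exp(2\pi i\tau/p)$. The disc $\operatorname{Im}\tau>1/2$ maps to $X$ with multiplicity $O(p)$. So a differential $\eta=\sum a_nt^{n-1}dt$ of norm $1$ has $|a_n|\ll\sqrt{pn}\exp(\pi n/p)$. For $\operatorname{Im}\tau\ge\sqrt3/2$ this gives $\int_0^t\eta=a_1t+O(p^2|t|^2)$, and (i) follows.

By Manin's theorem, $\Lambda$ is generated by cycles made of at most $p$ translates of the geodesic from $0$ to $i\infty$. Cutting each translate at the image of $i$, we see that these cycles have norm $\preceq1$. This proves the first assertion of (ii), and the integrality of the Riemann form gives the second. Finally, $\det(\theta_i\omega_k)$ is a non-zero polynomial of degree $2g$ in the coefficients of $\omega_1,\omega_2$ on these generators. So it is non-zero for some integer coefficients in $[0,2g]$.
\end{proof}

The next lemma is the usual formal immersion argument; compare \cite{DM}.

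\begin{lemma}\label{immersion}
If $\theta\in\T$ is non-zero, then $\theta\partial_c\ne0$ for every cusp $c$.
\end{lemma}

\begin{proof}
If $\theta\partial_c=0$ for one cusp, then this holds for all cusps by conjugation. Let $a_n(f,\cC)$ denote the coefficients of a weight $2$ form $f$ in the chart given by $\cC$. The non-zero Hecke-stable space $\theta^*H^0(X,\Omega^1)$ then has $a_1(f,\cC)=0$ for all $f$ and $\cC$. The $\ell$-isogenies of the Tate curve give
$$
a_n(T_\ell f,\cC)=a_{n\ell}(f,\cC')+\ell\, a_{n/\ell}(f,\cC'')\qquad(\ell\ne p),
$$
where $\cC\mapsto\cC'$ and $\cC\mapsto\cC''$ are conjugations by diagonal matrices. By induction, $a_n(f,\cC)=0$ on this space whenever $p\nmid n$. So each $f$ in it is invariant under all conjugates of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. These generate $\mathrm{SL}_2(\Z)$, so $f=0$, a contradiction.
\end{proof}

\begin{lemma}\label{bases}
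The vectors $\partial_c$ are integral, and $\hF(J)\preceq1$. There are $\Q$-bases $w_1,\dots,w_g$ of $\Lie J$ and $\eta_1,\dots,\eta_g$ of its dual, made of integral elements, with $\log\|w_i\|\preceq1$ and $\log\|\eta_i\|\preceq1$.
\end{lemma}

\begin{proof}
The curve $X(p)$ has a model over $\Z[\zeta_p]$ that is smooth along the cusps, with parameter $t$, see \cite[Chapter 10]{KM}. So $\partial_c$ is integral by the N\'eron mapping property. The vectors $\theta_i\mathrm{Tr}_{\Q(\zeta_p)/\Q}(\zeta_p^k\partial_c)$ are therefore rational, integral and of norm $\preceq1$. By Lemma \ref{immersion} they span a faithful $\T_\Q$-module, which must be $\Lie J$. Choose the $w_i$ among them.

By \eqref{falt}, the numbers $\hF(J)$, $\bigl|\log\|w_1\wedge\dots\wedge w_g\|\bigr|$ and $(\log\mathrm N\mathfrak n)/[F:\Q]$ are $\preceq1$. Take $F$ Galois. The ideal $\mathfrak n$ is Galois-stable and comes from $\Z$ outside $p$, so it divides a positive integer $m$ with $\log m\preceq1$. Let $(\eta_i)$ be $m$ times the basis dual to $(w_i)$. Cramer's rule bounds its norms.
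\end{proof}

\subsection{An upper bound for the N\'eron--Tate height}

\begin{lemma}\label{height}
Let $x,y\in X(\bar\Q)$ have $j$-invariants outside $\{0,1728,\infty\}$. Then
$$
\hh(x-y)\preceq1+\h(j(x))+\h(j(y)).
$$
\end{lemma}

\begin{proof}
This is a capacity estimate of a familiar kind. Passing through a third point if necessary, we may assume that $j(x)\ne j(y)$. Put $z=j-j(x)$ and $z'=j-j(y)$.

Let $\psi(Y,j)$ be the $p$-division polynomial of the curve with Weierstrass coefficients $-3j(j-1728)$ and $-2j(j-1728)^2$. Its degree and logarithmic height are $\preceq1$. It is separable for $j\ne0,1728$, and its roots generate the function field of $X(p)$ over $\bar\Q(j)$. For each root $\xi$ of $\psi(Y,j(x))$, consider
$$
\psi(\xi+Y,j(x)+z)/\psi_Y(\xi,j(x)).
$$
Let $C_v\ge1$ be the largest $v$-adic absolute value of a coefficient of these polynomials. Then $\sum_v\log C_v\preceq1+\h(j(x))$. By Hensel's lemma, or Rouch\'e's theorem, all roots of $\psi$ are analytic on $|z|_v<C_v^{-2}$ for finite $v$, and on $|z|_v<(10C_v)^{-2}$ for infinite $v$. If such a disc avoids $0$ and $1728$, the cover $X(p)\to X(1)$ splits over it, and so does $X\to X(1)$.

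Do the same at $y$, and shrink the discs so that they are disjoint and avoid $0$ and $1728$. We obtain disjoint discs $|z|_v<r_v$ and $|z'|_v<r_v$ embedded in $X$ around $x$ and $y$, with $r_v=1$ for almost all $v$, and
$$
\textstyle\sum_v\log r_v^{-1}\preceq1+\h(j(x))+\h(j(y)).
$$

Let $u_v$ be a N\'eron function of the divisor $x-y$. It is harmonic away from $x$ and $y$, with $u_v=\log|z|_v+a_v+o(1)$ at $x$ and $u_v=-\log|z'|_v+b_v+o(1)$ at $y$. N\'eron's formula, in the form of \cite[Section 5]{Gr}, gives $\hh(x-y)=\sum_v(a_v-b_v)$.

For $r<r_v$, let $\mu$ be the uniform probability measure on $|z|_v=r$ minus that on $|z'|_v=r$. At a finite place, take instead the masses at the boundary points of the two discs in the Berkovich curve. A potential of $\mu$ is obtained from $u_v$ by adding $\log^+(r/|z|_v)$ on the first disc and subtracting $\log^+(r/|z'|_v)$ on the second. It agrees with $u_v$ on the support of $\mu$. Since $\mu$ has total mass zero, its energy $-\int u_v\,d\mu$ is non-negative. By the mean value property this says $a_v-b_v+2\log r\le0$. Let $r\to r_v$ and sum over $v$.
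\end{proof}

\subsection{A factor of rank one}
Let $k$ be an imaginary quadratic field, other than $\Q(i)$ and $\Q(\sqrt{-3})$, in which $p$ is inert. Let $\mathcal Z_k$ be the sum of the points $(E,\mathcal O_k/p)$, where $E$ runs over the curves with CM by $\mathcal O_k$. This is a rational divisor. We use two theorems about a factor $A_f$ of $J$.
\begin{itemize}
\item By the Gross--Zagier formula \cite{YZZ,CST}, $\iota(\mathcal Z_k)$ has non-torsion image in $A_f$ if and only if $L'(f,1)L(f\otimes\chi_k,1)\ne0$.
\item If $L'(f,1)\ne0$, then $A_f(\Q)$ has rank $\dim A_f$. This is due to Gross--Zagier and Kolyvagin--Logachev; see \cite{KL,DLF}.
\end{itemize}

\begin{lemma}\label{heegner}
There are a non-zero abelian subvariety $A\subset J$ over $\Q$, with idempotent $\varepsilon$, and a point $Z\in A(\Q)$, such that:
\begin{itemize}
\item[(i)] $\hh(Z)\preceq1$, and $Z$ reduces to zero in $A(\F_3)$;
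\item[(ii)] $\theta\mapsto\theta Z$ is an isomorphism $\varepsilon\T_\Q\to A(\Q)\otimes\Q$;
\item[(iii)] for every abelian subvariety $G\subset A_\C$, the image of $A(\Q)$ in $A/G$ has rank at least $\dim A/G$.
\end{itemize}
\end{lemma}

\begin{proof}
We first find $k$ such that $Z_0=\iota(\mathcal Z_k)$ is non-zero. For large $p$ take $k=\Q(\sqrt{-m})$, where $0<m<p$, $-m$ is a non-residue, and $m$ is neither a square nor three times a square. The divisors $T_3\mathcal Z_k$ and $4\mathcal Z_k$ have degree $O(p)$. They differ, because the first contains points of conductor $3$. The gonality of $X$ is at least $7p(p-1)/1600$ by \cite{Ab}, so they are not linearly equivalent.

For each of the finitely many remaining $p$, some factor has $L'(f,1)\ne0$. This is classical for $p=11$ and is proved in \cite{DLF} for $p\ge13$. Twists of $f$ by odd quadratic characters unramified at $p$ have even functional equation. So \cite{FH} gives a field $k$ as above with $L(f\otimes\chi_k,1)\ne0$, and hence with $Z_0\ne0$. Such a field can be found by a finite search. In both cases $\hh(Z_0)\preceq1$ by Lemma \ref{height}.

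As $Z_0\in J_1$, it is not torsion. Let $\varepsilon$ be the smallest idempotent that fixes $Z_0$ in $J(\Q)\otimes\Q$, and let $A$ be the corresponding subvariety. The image of $Z_0$ in $J/A$ is torsion and reduces to zero modulo $3$, so $Z_0\in A$. Then $Z=(T_3-4)Z_0$ satisfies (i), and (ii) follows from the two theorems above.

For (iii), consider the identity component of the Zariski closure of $A(\Q)\cap G$. It is defined over $\Q$, so its rank equals its dimension by (ii). Hence $A(\Q)\cap G$ has rank at most $\dim G$.
\end{proof}

We fix $A$ and $Z$, and put $a=\dim A$ and $e=\Delta\varepsilon\in\T$. We number the $\theta_i$ so that $\theta_1Z,\dots,\theta_aZ$ are independent.

\subsection{Slopes and Liouville's inequality}\label{slopes}
Let $(\cA,L)$ be as in Section 2, let $D\ge1$, and fix a finite subset of $\cA(\Q)$. We recall the results of Moret-Bailly and Bost; see \cite[Section 4]{Bo1} and \cite{Bo2,Ga}. Over a suitable number field, $\cA$ has a smooth semistable model, with a cubical Hermitian extension of $L^D$, such that:
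\begin{itemize}
\item each given point $x$ extends to a section, and $x^*L^D$ has degree $D\hh(x)$;
\item the module of global sections, with the $L^2$-norms for the Haar probability measures, is semistable of slope $-\frac12\hF(\cA)+\frac14\log(D^n\chi(\cA))+O(n)$.
\end{itemize}
If non-zero periods have norm at least $1/H$, with $H\ge n+1$, the sub-mean inequality on a ball of radius $1/(2H)$ gives
\begin{equation}\label{sup}
\log\|s\|_{\sup}\le\log\|s\|_{L^2}+O(D+\log\chi(\cA)+n\log H).
\end{equation}

Let $\cE=\cE_0$ be an orthogonal sum of copies of this module. Suppose that we have linear maps $\phi_i$ from $\cE_{i-1}$ to $x_i^*L^D$, defined on the generic fibres, with kernels $\cE_i$. Additivity of the degree gives
\begin{equation}\label{degree}
\widehat{\deg}(\cE/\cE_m)=\sum_{i\le m,\ \phi_i\ne0}\Bigl(D\hh(x_i)+\sum_v\log\|\phi_i\|_v\Bigr).
\end{equation}

\begin{lemma}\label{liouville}
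Let $\ell\ne p$ be a prime. If $x\in J(\Q)$ is non-zero and $x\equiv0\pmod{\ell^k}$, then $k\log\ell\preceq1+\hh(x)$. Every non-torsion $x\in J(\Q)$ satisfies $-\log\hh(x)\preceq1$.
\end{lemma}

\begin{proof}
The bundle $L^2$ is very ample. Apply \eqref{degree} to its sections, evaluating first at $0$ and then at $x$. By semistability the left side is at least $-\hF(J)-O(g)$. The second evaluation has norm at most $\ell^{-k}$ above $\ell$. So by \eqref{sup} the right side is at most $2\hh(x)-k\log\ell+p^{O(1)}$. This proves the first assertion.

It follows that the rational points with $\hh\le1$ are distinct modulo $3^k$ for some $k\preceq1$. There are thus at most $\exp(p^{O(1)})$ of them. Counting the multiples of $x$ among them gives the second assertion.
\end{proof}

\section{Baker's method on abelian varieties}

In this section we prove one proposition, which will be applied twice. The reason for proving it afresh is that no loss exponential in the dimension can be allowed.

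\subsection{The statement}
Let $(\cA,L)$ be as in Section 2, with good reduction at $3$. We are given:
\begin{itemize}
\item a $\Q$-basis $w_1,\dots,w_n$ of $\Lie\cA$ made of integral vectors;
\item independent points $x_1,\dots,x_a\in\cA(\Q)$, with $1\le a\le n$;
\item a tuple $\Phi=(\Phi_1,\dots,\Phi_b)$ of integral linear forms on $\Lie\cA$, defined over $\Q$ and of norm at most $B$, where $b\ge0$ and $B\ge3$.
\end{itemize}
Put $N=b+n$. Let $H$ be an integer larger than a suitable absolute constant and than all the numbers
\begin{equation}\label{H}
N,\quad \hF(\cA),\quad \log\chi(\cA),\quad \log\|w_i\|,\quad \hh(x_i),\quad \|\omega\|^{-1},
\end{equation}
where $\omega$ runs over the non-zero periods. Set
$$
\GG=\GG_{\mathrm a}^b\times\cA,\qquad W=\{(\Phi(z),z):z\in\Lie\cA\}\subset\Lie\GG .
$$
We identify $\cA$ with $0\times\cA$, and put $\Sigma(S)=\{\sum m_ix_i:0\le m_i<S\}$.

Let $D_0,D,M,S,K$ be positive integers with $D\ge2$, and put $U=MS$. Below, $G$ denotes a proper connected algebraic subgroup of $\GG_\C$. It is a product $G_0\times G_1$ of a linear subspace and an abelian subvariety. Let $r_0$ and $r_1$ be their codimensions, and let $r=r_0+r_1$. Let $\lambda$ be the codimension of $W\cap\Lie G$ in $W$, and let $\rho$ be the rank of the group generated by the $x_i$ modulo $G$. Define
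$$
\cN(G)=\frac{M^{\lambda}\,|\Sigma(S)\bmod G|\,\chi(G_1)}{D_0^{r_0}D^{r_1}\chi(\cA)} .
$$

\begin{proposition}\label{baker}
The following four conditions cannot hold together.
\begin{itemize}
\item[(a)] Some $G$ satisfies $\cN(G)\le H^{-3r}$.
\item[(b)] Every $G$ satisfies $K^{\rho}\cN(G)>H^{2r}$.
\item[(c)] $H^{10}\bigl(DK^2S^2+D_0\log(BKS)+M\log(2D_0)\bigr)\le U$.
\item[(d)] Either $b=0$ and all $x_i$ reduce to zero modulo $3$; or each $x_i$ has a complex logarithm $u_i$ with $\|u_i\|\le H$ and $\max_k|\Phi_k(u_i)|\le(HKS)^{-3U}$.
\end{itemize}
\end{proposition}

In the rest of this section we assume (a)--(d) and derive a contradiction.

Let $\cE$ be the module of sums $s=\sum_\mu Y^\mu s_\mu$, where $Y^\mu$ runs over the monomials on $\GG_{\mathrm a}^b$ of degree at most $D_0$ in each variable and the $s_\mu$ are sections of $L^D$. We declare the monomials orthonormal. By Section \ref{slopes}, $\cE$ has slope at least $-O(H)$.

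Put $S'=2aNKS\le2H^2KS$. The \emph{type} of a point $x=\sum m_ix_i\in\Sigma(S')$ is the number $k(x)$ of indices with $m_i\ge S$. Consider the pairs $(x,\nu)$ with
$$
x\in\Sigma(S'),\qquad \nu\in\Z_{\ge0}^n,\qquad |\nu|<(3N-k(x))M .
$$
Order them first by type and then by $|\nu|$. Let $\phi_{x,\nu}(s)$ be the coefficient of $z^\nu$ in
\begin{equation}\label{expansion}
\sum_\mu\Phi(z)^\mu s_\mu(x+\exp z),\qquad z=z_1w_1+\dots+z_nw_n .
\end{equation}
We define $\phi_{x,\nu}$ only on the common kernel of the preceding maps. There the terms of lower degree vanish, so it is a well-defined map to $x^*L^D$. It is defined over $\Q$, so its norms at all infinite places agree.

\subsection{The zero estimate}
We show that the last kernel is zero. We use Philippon's multiplicity estimate in the sharp form of Nakamaye \cite[Theorem 1]{Na}. Let $\Sigma\ni0$ be a finite set, and suppose that a non-zero section of $\mathcal O(D_0,\dots,D_0)\boxtimes L^D$ on $(\mathbb P^1)^b\times\cA$ vanishes along $W$ to order greater than $NM$ at all sums of $N$ points of $\Sigma$. Then some $G$ satisfies
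\begin{equation}\label{zero}
(M/N)^{\lambda}\,|\Sigma\bmod G|\,\deg\overline G\le\deg\overline\GG ,
\end{equation}
where the degrees are taken with respect to this bundle.

A non-zero element of the last kernel satisfies the hypothesis with $\Sigma=\Sigma(2aKS)$. We have
$$
\deg\overline G\ge(\dim G)!\,D_0^{\dim G_0}D^{\dim G_1}\chi(G_1),
$$
with equality for $\GG$. Next, choose $\rho$ of the $x_i$ whose images in $(\cA/G_1)\otimes\Q$ have a determinant of largest absolute value. In this basis, every point of $\Sigma(S)$ has coordinates in $(-aS,aS)$. Translate $\Sigma(S)$ by the combinations of the chosen points with coefficients in $2aS\cdot\{0,\dots,K-1\}$. The translates are disjoint modulo $G$, so
$$
|\Sigma(2aKS)\bmod G|\ge K^\rho|\Sigma(S)\bmod G| .
$$
Now \eqref{zero} gives $K^\rho\cN(G)\le N^{\lambda+r}\le H^{2r}$, contrary to (b).

\subsection{The points of type zero}
We show that at most a quarter of the non-zero maps $\phi_{x,\nu}$ have $k(x)=0$. Take $G$ as in (a).

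Suppose that more than $\dim G_0$ exponents of $Y^\mu$ lie strictly between $0$ and $D_0$. The corresponding variables satisfy a linear relation on $G_0$, and this expresses $Y^\mu$ through lexicographically smaller monomials of partial degrees at most $D_0$. Hence the restrictions of the $Y^\mu$ to $G_0$ span a space $V$ of dimension at most $(2N)^{r_0}(D_0+1)^{b-r_0}$.

Choose $\lambda$ directions that complement $W\cap\Lie G$ in $W$. If the derivatives of $s$ of order less than $m$ in these directions vanish on a coset $x+G$, then those of order $m$ restrict to elements of $V\otimes H^0(x+G_1,L^D)$. So vanishing to order $3NM$ along $W$ on all of $\Sigma(S)+G$ imposes at most
$$
|\Sigma(S)\bmod G|\,(3NM)^\lambda\,(\dim V)\, D^{n-r_1}\chi(G_1)
$$
linear conditions. As $\cE$ has rank $(D_0+1)^bD^n\chi(\cA)$, the proportion in question is at most $(6N^2)^r\cN(G)\le1/4$.

\subsection{Estimates at all points}
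We show that each term of \eqref{degree} is at most $O(U/H)$. All the estimates use (c). First, $D\hh(x)\le Da^2S'^2H=O(U/H)$.

At a finite place, expand \eqref{expansion} in integral coordinates on the formal group. This does not change the leading form. The $s_\mu$ have integral expansions. Each $\Phi_k$ becomes a series with integral differential, so its part of degree $m$ has denominator dividing $m$. In degrees below $3NM$, a product of at most $bD_0$ such series therefore has denominator dividing
$$
\prod_{i\le bD_0}\operatorname{lcm}\bigl(1,\dots,\lfloor3NM/i\rfloor\bigr).
$$
Since the $w_i$ are integral, the finite places contribute at most $O(NM\log(2ND_0))$, which is $O(U/H)$.

At an infinite place, trivialize $L^D$ around $x$ so that the metric has weight $\exp(-\pi D\|z\|^2/2)$. For $s$ of norm $1$, \eqref{sup} bounds \eqref{expansion} by $\exp(O(U/H))$ on $\|z\|\le1$. Cauchy's inequality costs a further factor $(n\exp H)^{3NM}=\exp(O(U/H))$.

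\subsection{Extrapolation}
Now let $k(x)\ge1$. We show that the corresponding term of \eqref{degree} is at most $-U/2+O(U/H)$.

Choose $i$ with $m_i\ge S$, and put $x'=x-m_ix_i$. The points $x'+mx_i$ with $0\le m<S$ have type $k(x)-1$. So any $s$ in the domain of $\phi_{x,\nu}$ vanishes at these points along $W$ to order at least $|\nu|+M$. Take $s$ of norm $1$, and write $\partial^{[\nu]}=\partial^\nu/\nu!$ for the divided derivative in the coordinates $z_1,\dots,z_n$.

Suppose that the first alternative of (d) holds, and let $v\mid3$. Trivialize $L^D$ on the formal group. Then $f(z)=s(\exp z)$ is analytic and bounded by $1$ on $\|z\|_v<3^{-1/2}$, while $\log x'$ and $\log x_i$ have norm at most $1/3$. Hence
$$
\varphi(\xi)=(\partial^{[\nu]}f)(\log x'+\xi\log x_i)
$$
is bounded by $3^{|\nu|/2}$ on $|\xi|_v<3^{1/2}$. It has at least $MS=U$ zeros in $|\xi|_v\le1$. By the Schwarz lemma, $\|\phi_{x,\nu}(s)\|_v=|\varphi(m_i)|_v\le3^{(|\nu|-U)/2}$, which suffices.

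Suppose that the second alternative holds. For $y=\sum n_kx_k\in\Sigma(S')$ put $u_y=\sum n_ku_k$. Let $\vartheta_\mu$ be the theta function of $s_\mu$, so that $\|s_\mu(\exp z)\|=|\vartheta_\mu(z)|\exp(-\pi D\|z\|^2/2)$. Define
$$
f(z)=\sum_\mu\Phi(z)^\mu\vartheta_\mu(z),\qquad f_y(z)=\sum_\mu\Phi(z-u_y)^\mu\vartheta_\mu(z).
$$
The expansion of $f_y$ at $u_y$ is \eqref{expansion} for the point $y$. On the ball $\|z\|\le6H^2S'$, conditions (c) and (d) together with \eqref{sup} give
$$
|f|\le\exp(O(U/H)),\qquad |f-f_y|\le(6S')^{-U}\exp(O(U/H)).
$$

Put $\varphi(\xi)=(\partial^{[\nu]}f)(u_{x'}+\xi u_i)$. By Cauchy's inequality, $|\varphi|\le\exp(O(U/H))$ on $|\xi|\le4S'$. Comparing $f$ with $f_y$ for $y=x'+mx_i$, we see that the first $M$ Taylor coefficients of $\varphi$ at each of $0,\dots,S-1$ are at most
$$
\gamma=(6S')^{-U}\exp(O(U/H)).
$$
Apply Newton's interpolation formula with these $S$ nodes, each repeated $M$ times. Distinct nodes differ by at least $1$, so a divided difference of order $m$ is at most $2^m\gamma$. Estimating the remainder on $|\xi|=4S'$, we get
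$$
|\varphi(m_i)|\le(2S')^U\gamma+\tfrac43\,3^{-U}\max_{|\xi|=4S'}|\varphi(\xi)|\le3^{-U}\exp(O(U/H)).
$$
A bound of the same form follows for $|\partial^{[\nu]}f_x(u_x)|$, and hence for $\|\phi_{x,\nu}(s)\|$. This proves the claim.

Combining the last four subsections with \eqref{degree}, we find that the slope of $\cE$ is at most $-3U/8+O(U/H)$. But it is at least $-O(H)$, and $U\ge H^{10}$. This contradiction proves Proposition \ref{baker}. \qed

\section{Computations}

\subsection{Upper bound for the degree of $A$}
We claim that
\begin{equation}\label{degA}
\chi(A)^{1/a}\preceq1 .
\end{equation}
Apply Proposition \ref{baker} with $\cA=A$, $x_i=\theta_iZ$, $b=0$ and $B=3$. The vectors $ew_i$ contain an integral basis of $\Lie A$. So \eqref{falt} shows that $\hF(A)$ and $\log\chi(A)$ are $\preceq1$, and we can choose $H\preceq1$ in \eqref{H}. Take
$$
D_0=1,\qquad D=2,\qquad S=H^{11},\qquad K=H^6 .
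$$
Here $\lambda=r$. Lemma \ref{heegner} gives $\rho\ge r$ and condition (d).

If (a) fails for $M=1$, then $G=0$ gives $\chi(A)\le H^{14a}$. Otherwise let $M$ be the largest integer for which (a) holds. Since (a) fails for $M+1\le2M$, every $G$ has $\cN(G)>H^{-4r}$. So (b) holds, and (c) must fail. This forces $M<H^{34}$. Taking $G=0$, we get $\chi(A)\le(MSH^4)^a\le H^{49a}$, which proves \eqref{degA}.

\subsection{The relation between $P$ and $Z$}\label{relation}
Let $P\in X(\Q)$. Both theorems are trivial for the thirteen rational CM values of $j$, so we assume that $P$ is not a CM point. Put
$$
\mathcal H=\log\bigl(2+\h(j(P))\bigr),\qquad Q=m_0\,\iota(P)\in J_1 .
$$
By the choice of $m_0$,
\begin{equation}\label{Q}
Q=m_0(T_3-4)(P-c)\quad\text{for every cusp }c .
\end{equation}
The points of $T_3P$ have $j$-invariants of height $O(1+\h(j(P)))$. So Lemma \ref{height} gives $\log(2+\hh(eQ))\preceq\mathcal H$.

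By Lemma \ref{heegner}, the points $eQ,\theta_1Z,\dots,\theta_aZ$ generate a lattice of rank $a$ in $J_1$. By Lemma \ref{liouville} and Minkowski's theorem, its covolume is at least $\exp(-p^{O(1)})$. The sublattice generated by the $\theta_iZ$ has covolume at most $\exp(p^{O(1)})$. Let $m_1$ be its index. By Cramer's rule,
\begin{equation}\label{alpha}
m_1eQ=\alpha Z,\qquad \alpha\in\T,\qquad \log m_1\preceq1,\qquad \log(2+|\alpha|)\preceq\mathcal H .
\end{equation}
We shall prove that
\begin{equation}\label{goal}
\log^+|j(P)|\preceq\mathcal H,\qquad \log\delta(P)\preceq\mathcal H+\sum_{\ell\mid\delta(P)}\ell^2 .
\end{equation}
In the next two subsections we assume that $\alpha$ induces an isogeny of $A$. The other case is treated in Section \ref{special}.

\subsection{Upper bound for $|j(P)|$}\label{arch}
Take $c$ and $t$ from Lemma \ref{periods}(i). By \eqref{Q}, the point $Q$ has a logarithm $z_Q$ with $\|z_Q\|\le\exp(p^{O(1)})|t|$. Let $z_0\in\Lie J(\C)$ be a logarithm of $Z$ of norm $\preceq1$. By \eqref{alpha}, $m_1ez_Q-\alpha z_0$ is a period. Let $m_2$ be the index in $\Lambda$ of the span of the $\theta_i\omega_k$. Then
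$$
m_2\alpha z_0+\beta_1\omega_1+\beta_2\omega_2=m_1m_2\,ez_Q
$$
for some $\beta_1,\beta_2\in\T$. As $\Lambda$ has covolume $2^g$, we have $\log m_2\preceq1$ and $\log(2+|\beta_k|)\preceq\mathcal H$.

Consider the homomorphism
$$
\Psi=(em_2\alpha,\ e\beta_1,\ e\beta_2):J^3\to A .
$$
We apply Proposition \ref{baker} with $\cA=J^3$, $b=a$, and
$$
x_i=(\theta_iZ,0,0),\qquad u_i=(\theta_iz_0,\theta_i\omega_1,\theta_i\omega_2)\qquad(1\le i\le a).
$$
For $\Phi$ we take the pullbacks under $\Psi$ of $a$ of the forms $\eta_k$ that are independent on $\Lie A$. Since $\T$ is commutative, $\Psi(u_i)=m_1m_2e^2\theta_iz_Q$. So we can choose $B$ with
\begin{equation}\label{small}
\log B\preceq\mathcal H,\qquad \|\Phi_k\|\le B,\qquad |\Phi_k(u_i)|\le B|t| .
\end{equation}

By \eqref{degA}, we can choose $H\preceq1$ that satisfies \eqref{H} and also $\|u_i\|\le H$ and $\chi(A)\le H^a$. Put
$$
S=H^{11},\quad K=H^{60},\quad R=H^{150},\quad D=R^4\lceil\log B\rceil,\quad M=RD .
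$$
Let $D_0$ be the least positive integer for which (a) holds.

To bound $D_0$, let $A'$ be the orthogonal complement of $A$ in $J$, and take $G=0\times A'^3$. Complementary subvarieties have the same Euler characteristic for a principal polarization, so $\chi(A')/\chi(J)\le\chi(A)$. As $\Psi$ kills $A'^3$, we have $r_0=a$ and $\lambda=r_1=3a$. Hence $\cN(G)\le(R^3SH^3/D_0)^a$, and therefore
$$
D_0\le R^3SH^{15}\le R^4 .
$$
Condition (c) follows at once.

We turn to (b). For any $G$, put $\kappa=r-\lambda$. This is the codimension of $G_0+\Phi(\Lie G_1)$ in $\C^a$. So $0\le\kappa\le r_0$ and $\kappa\le\dim A/\Psi(G_1)$. Because $\alpha$ is an isogeny of $A$, the points $\Psi(x_i)$ span $A(\Q)\otimes\Q$. Lemma \ref{heegner}(iii) then gives $\kappa\le\rho$. Also $\chi(G_1)/\chi(J^3)\ge2^{-r_1}$, and so
\begin{equation}\label{lower}
\cN(G)\ge(R/2)^{r_1}M^{r_0-\kappa}D_0^{-r_0} .
\end{equation}
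This inequality holds for any value of $D_0$, and shows that (a) fails for the value $1$. Thus $D_0\ge2$, and by minimality $\cN(G)>H^{-4r}$ for every $G$.

If $\kappa\ge r/10$, then $K^\rho\ge H^{6r}$, and (b) holds for $G$. If $\kappa<r/10$, we use $M\ge R^5$ and $D_0\le R^4$ in \eqref{lower} to get
$$
\cN(G)\ge(R/2)^{r}R^{-5\kappa}\ge(\sqrt R/2)^r>H^{2r},
$$
and (b) holds again.

Hence (d) fails. By \eqref{small} this means $B|t|>(HKS)^{-3U}$, where $U=H^{761}\lceil\log B\rceil$. So $\log|t|^{-1}\preceq\mathcal H$, and Lemma \ref{periods}(i) gives the first inequality of \eqref{goal}.

\subsection{Upper bound for $\delta(P)$}\label{finite}
Let $\ell$ be a prime dividing $\delta(P)$. By Tate's uniformization, $\mathrm{Gal}(\bar\Q_\ell/\Q_\ell)$ acts on $E[p]$ with eigenvalues in $\F_p$ whose ratio is the cyclotomic character. In the normalizer of a non-split Cartan subgroup such a ratio is $\pm1$. So $\ell\equiv\pm1\pmod p$, and in particular $\ell\ne2,3,p$.

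Over $\Z_\ell[\zeta_p]$, the point $P$ reduces to a cusp $c$, and the parameter $t(P)$ has valuation $k_\ell=v_\ell(\delta(P))/p$. By \eqref{Q} and \eqref{alpha}, $\alpha Z\equiv0\pmod{\ell^{k_\ell}}$.

Let $m_3\ne0$ be the determinant of $\alpha$ on $\varepsilon\T_\Q$, so that $\log|m_3|\preceq\mathcal H$. By the Cayley--Hamilton theorem, $m_3Z\equiv0\pmod{\ell^{k_\ell}}$. The point $Z_\ell=(T_\ell-\ell-1)Z$ is non-zero, lies in the formal group at $\ell$, and has $\hh(Z_\ell)\preceq\ell^2$. On this formal group, multiplication by $m_3$ raises valuations by exactly $v_\ell(m_3)$. So Lemma \ref{liouville} gives
$$
\bigl(k_\ell-v_\ell(m_3)\bigr)\log\ell\preceq\ell^2 .
$$
Summing over $\ell$, we obtain the second inequality of \eqref{goal}.

\subsection{Final results}
We have $\h(j(P))=\log^+|j(P)|+\log\delta(P)$. If $\log^+|j(P)|\le\log\delta(P)$, Theorem \ref{main1} is immediate from \eqref{goal}. Otherwise \eqref{goal} gives $\log^+|j(P)|\preceq\log(2+2\log^+|j(P)|)$, whence $\log^+|j(P)|\preceq1$. This proves Theorem \ref{main1}. For Theorem \ref{main2}, add the two inequalities of \eqref{goal} and absorb $\mathcal H$ in the same way.

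\section{The case where $\alpha$ is not an isogeny}\label{special}

It remains to prove \eqref{goal} when $\varepsilon'\alpha=0$ for some non-zero idempotent $\varepsilon'\in\varepsilon\T_\Q$. Put $\theta=\Delta\varepsilon'$. By \eqref{alpha}, the point $\theta Q$ is torsion. It lies in $J_1$, so $\theta Q=0$.

By Lemmas \ref{immersion} and \ref{bases}, for each cusp $c$ one of the numbers $\eta_i(\theta\partial_c)$ is a non-zero element $\gamma_c$ of $\Z[\zeta_p]$. All its conjugates are at most $\exp(p^{O(1)})$. The product formula gives
\begin{equation}\label{gamma}
-\log|\gamma_c|_v\preceq1\quad\text{for every place } v .
\end{equation}

At the infinite place, take $c,t,y$ from Lemma \ref{periods}(i). By \eqref{Q}, the vector $m_0(T_3-4)\theta(t\partial_c+y)$ is a period of norm at most $\exp(p^{O(1)})|t|$. If it is non-zero, Lemma \ref{periods}(ii) gives $\log|t|^{-1}\preceq1$. If it is zero, then $\theta\partial_c=-\theta y/t$. Hence $|\gamma_c|\le\exp(p^{O(1)})|t|$, and \eqref{gamma} gives the same bound. In both cases $\log^+|j(P)|\preceq1$.

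For $\ell\mid\delta(P)$, take $c$ and $k_\ell$ as in Section \ref{finite}. The $\ell$-adic logarithm of $P-c$ is $\sum_{n\ge1}b_nt(P)^n/n$, with integral vectors $b_n$ and $b_1=\partial_c$. So it is congruent to $t(P)\partial_c$ modulo $\ell^{2k_\ell}$. By \eqref{Q} it is killed by $\theta$. Hence $\gamma_c\equiv0\pmod{\ell^{k_\ell}}$ in $\Z_\ell[\zeta_p]$, and \eqref{gamma} gives $k_\ell\log\ell\preceq1$. Summing over $\ell$ gives the second inequality of \eqref{goal}. This completes the proofs of Theorems \ref{main1} and \ref{main2}.

\end{document}
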